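\documentclass[11pt]{article}
\usepackage[total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\newtheorem{THM}{\textbf{Theorem}}
\newtheorem{CON}[THM]{\textbf{Conjecture}}
\newtheorem{COR}[THM]{\textbf{Corollary}}
\newtheorem{CLA}{\textbf{Claim}}[section]

\newcommand{\qqed}{\hfill $\blacksquare$\vspace{1mm}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\cir}{circ}

\begin{document}
\title{Non-Hamiltonian graphs with toughness beyond $9/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chv\'atal conjectured in 1973 that some constant toughness $t_0$ forces a Hamilton cycle. Bauer, Broersma, and Veldman showed in 2000 that $t_0\ge 9/4$, and their bound has stood since then. In this paper, we prove that $t_0\ge 19/8$. In fact, for every $t<19/8$ we construct $t$-tough graphs on $n$ vertices with no cycle longer than $n^{1-\varepsilon}$, where $\varepsilon=\varepsilon(t)>0$. We also determine exactly when toughness forces a cycle of polynomial length: every toughness $t>2$ does, whereas a $2$-tough graph can have circumference $O(\log^2 n)$. This replaces the condition $t>14$ of Segal and Verstraete by the best possible one, and disproves their conjecture that $t>1$ suffices. The proofs rest on a new obstruction to spanning closed trails in hypergraphs and on a theorem about $3$-connected spanning subgraphs of bounded degree.
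\end{abstract}

\section{Introduction}

All graphs below are finite and have no loops or parallel edges. For a graph $G$, we use $V(G)$, $E(G)$, $\delta(G)$, and $\Delta(G)$ for its vertex set, edge set, minimum degree, and maximum degree. We write $c(G)$ for the number of its components and $\cir(G)$ for its \emph{circumference}, the length of a longest cycle. Deleting a set $S$ of vertices from $G$ gives the graph $G-S$. The graph $K_k\vee G$ is obtained by adding to $G$ a clique of $k$ new vertices, each adjacent to every vertex of $G$. A \emph{trail} is a walk that repeats no edge, and a single vertex counts as a closed trail. The set of integers from $p$ to $q$ is written $[p,q]$.

Given a real number $t>0$, a graph $G$ is \emph{$t$-tough} if every set $S\subseteq V(G)$ with $c(G-S)\ge 2$ has size at least $t\cdot c(G-S)$. A Hamiltonian graph is $1$-tough. When Chv\'atal~\cite{Chv} introduced toughness, he proposed the following partial converse.

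\begin{CON}\label{con:chvatal}
For some constant $t_0$, all $t_0$-tough graphs with at least three vertices are Hamiltonian.
\end{CON}

Since $2$-tough graphs have $2$-factors~\cite{EJKS}, the value $t_0=2$ was for a long time the natural candidate. It was ruled out in 2000 by Bauer, Broersma, and Veldman~\cite{BBV}.

\begin{THM}\label{thm:bbv}
For every $t$ with $0<t<\frac94$, there is a $t$-tough graph with no Hamilton path.
\end{THM}

Many positive results combine toughness with a second hypothesis; see the survey~\cite{BBS}. For example, a $t$-tough graph on $n\ge3$ vertices is Hamiltonian if its minimum degree exceeds $\frac{n}{t+1}-1$~\cite{BBHV}. Shan and Tanyel~\cite{ST} proved, for integers $t\ge4$, that it is Hamiltonian if its degree sequence satisfies a condition conjectured by Ho\`ang. Shan~\cite{Shan} showed that toughness $4$ suffices for large dense almost regular graphs. Without further hypotheses, Christoph, Hunter, and Sudakov~\cite{CHS} obtained almost spanning cycles from polylogarithmic toughness.

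In the other direction, Theorem~\ref{thm:bbv} has remained the best result (see~\cite{CHS,Shan}). Thus it was not known whether any degree condition is needed once $t\ge \frac94$. Our main result shows that $t_0$ cannot be smaller than $\frac{19}{8}$, and that below this value toughness does not even force a cycle of linear length.

\begin{THM}\label{main}
For every $t$ with $0<t<\frac{19}{8}$, there is $\varepsilon>0$ such that the following hold.
\begin{enumerate}[(1)]
\item For infinitely many $n$, some $t$-tough graph $G$ on $n$ vertices has $\delta(G)\ge \varepsilon n$ and has no Hamilton path.
\item For infinitely many $n$, some $t$-tough graph $G$ on $n$ vertices has $\cir(G)\le n^{1-\varepsilon}$.
\end{enumerate}
\end{THM}

This does not decide Conjecture~\ref{con:chvatal}, and we do not claim that $\frac{19}{8}$ is optimal. Sublinear circumference appears to be new already for $t=2$, where a recent construction of Lesniak and Schmeichel, reported in~\cite{SV}, has circumference $(\frac12+o(1))n$.

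Part (2) raises the question of how short the longest cycle of a tough graph can be. Segal and Verstraete~\cite{SV} found cycles of polynomial length in $t$-tough graphs for $t>14$, and cycles of length $\exp(\Omega(\sqrt{\log n}))$ for $t>2$. They also made the following conjecture~\cite[Conjecture 1.5]{SV}.

\begin{CON}\label{con:sv}
If $t>1$, then there is $\alpha>0$ such that $\cir(G)\ge n^{\alpha}$ for all $t$-tough graphs $G$ on $n\ge3$ vertices.
\end{CON}

We show that the conclusion of Conjecture~\ref{con:sv} holds precisely when $t>2$.

\begin{THM}\label{thm:threshold}
The following hold.
\begin{enumerate}[(1)]
\item For every $t>2$, there is $\alpha>0$ such that $\cir(G)\ge n^{\alpha}$ for all $t$-tough graphs $G$ on $n\ge 3$ vertices.
\item For infinitely many $n$, some $2$-tough graph $G$ on $n$ vertices has $\cir(G)=O(\log^2 n)$.
\end{enumerate}
\end{THM}

For $t\ge1$, let $\sigma(t)$ be the \emph{shortness exponent} of the $t$-tough graphs, that is, the limit inferior of $\log \cir(G)/\log |V(G)|$ over such graphs as $|V(G)|\to\infty$. The two theorems give the following.

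\begin{COR}
We have $\sigma(t)=0$ for $1\le t\le 2$, and $0<\sigma(t)<1$ for $2<t<\frac{19}{8}$.
\end{COR}

Our examples come from hypergraphs. A \emph{hypergraph} $H$ consists of a finite set of \emph{points} and a finite family of \emph{hyperedges}, each a set of at least two points. Hyperedges may be repeated. The \emph{incidence graph} $I(H)$ is the bipartite graph in which each hyperedge is joined to the points it contains. For a partition $\cP$ of the points, let
\[
w_H(\cP)=\sum_{e}\big(|\{X\in\cP: X\cap e\ne\emptyset\}|-1\big),
\]
where $e$ runs over the hyperedges. We call $H$ \emph{weakly $t$-partition-connected} (cf.~\cite{FKK}) if $w_H(\cP)\ge t(|\cP|-1)$ for every partition $\cP$. Theorem~\ref{main} is derived from the next result.

\begin{THM}\label{thm:hypergraph}
For every $t$ with $0<t<\frac{19}{8}$, there is a weakly $t$-partition-connected hypergraph $H$ with at least three points such that no closed trail of $I(H)$ contains all the points.
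\end{THM}

The positive half of Theorem~\ref{thm:threshold} is derived from a structural property of tough graphs.

\begin{THM}\label{thm:subgraph}
Let $t>2$ and $\gamma=\max\{1,\frac1{t-2}\}$. Every $t$-tough graph on at least four vertices has a $3$-connected spanning subgraph of maximum degree at most $700\gamma$.
\end{THM}

Section~\ref{sec:main} deduces Theorems~\ref{main} and~\ref{thm:threshold} from these two results. Theorem~\ref{thm:hypergraph} is then proved in Section~\ref{sec:hyper}, and Theorem~\ref{thm:subgraph} in Section~\ref{sec:sub}.

\section{Proofs of Theorems~\ref{main} and~\ref{thm:threshold}}\label{sec:main}

For the lower bound on the circumference, we use a theorem of Jackson and Wormald~\cite{JW}.

\begin{THM}\label{thm:jw}
For every $D\ge3$, there are $a,\beta>0$ such that each $3$-connected graph with $n$ vertices and maximum degree at most $D$ has a cycle of length at least $an^{\beta}$.
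\end{THM}

We begin by turning a hypergraph $H$ into a graph $L(H)$. Its vertices are the points of $H$ and the pairs $(v,e)$ in which $e$ is a hyperedge and $v\in e$. For each point $v$ and each hyperedge $e$, let
\[
Q_v=\{v\}\cup\{(v,f): v\in f\}
\qquad\text{and}\qquad
Q_e=\{(u,e):u\in e\}.
\]
Two vertices of $L(H)$ are adjacent if they lie together in one of these sets. Equivalently, $L(H)$ is the line graph of the graph obtained from $I(H)$ by attaching a pendant edge to each point.

\begin{CLA}\label{cla:tough}
If $H$ is weakly $t$-partition-connected and $k\ge t$ is an integer, then $K_k\vee L(H)$ is $t$-tough.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:tough}]
Every cutset of $K_k\vee L(H)$ consists of the $k$ added vertices and a set $S\subseteq V(L(H))$. Define a partition $\cP$ of the points as follows. Each point $v$ with $Q_v\subseteq S$ is a class on its own. Two other points $u,v$ are in the same class if the cliques $Q_u\setminus S$ and $Q_v\setminus S$ lie in the same component of $L(H)-S$. The sets $Q_v$ cover $V(L(H))$, so $|\cP|\ge c(L(H)-S)$.

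For a hyperedge $e$, all points $v\in e$ with $(v,e)\notin S$ belong to one class, since $Q_e$ is a clique. Hence $e$ meets at most $|S\cap Q_e|+1$ classes. The sets $Q_e$ are pairwise disjoint, and so
\[
k+|S|\ge t+w_H(\cP)\ge t|\cP|\ge t\cdot c(L(H)-S).\qedhere
\]
\end{proof}

\begin{CLA}\label{cla:glue}
If two weakly $t$-partition-connected hypergraphs have exactly one point in common, then their union is weakly $t$-partition-connected.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:glue}]
Let $H$ be the union, and let a partition $\cP$ of its points induce $\cP_1$ and $\cP_2$ on the two hypergraphs. The class of the common point appears in both, so
$w_H(\cP)\ge t(|\cP_1|-1)+t(|\cP_2|-1)\ge t(|\cP|-1)$.
\end{proof}

Each edge of $L(H)$ has both ends in $Q_a$ for exactly one vertex $a$ of $I(H)$. We call $a$ the \emph{label} of the edge. The next claim is the usual correspondence of Harary and Nash-Williams~\cite{HNW}.

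\begin{CLA}\label{cla:trail}
Let $P$ be a cycle, or a path with at least one edge, in $L(H)$. Then the labels of the edges of $P$ form the vertex set of a trail of $I(H)$, which is closed if $P$ is a cycle. In particular, if $L(H)$ is Hamiltonian, then a closed trail of $I(H)$ contains all the points.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:trail}]
Follow $P$ and record the labels. The label can change only at a vertex $(v,e)$, and there it changes from $v$ to $e$ or from $e$ to $v$. This is a step along the edge $ve$ of $I(H)$. Since $P$ passes through $(v,e)$ at most once, no edge of $I(H)$ is repeated. For the last assertion, note that every edge of $L(H)$ incident with a point $v$ has label $v$.
\end{proof}

Now fix a point of $H$ as its \emph{root}, and let $p$ be the number of other points. Let $H_0$ consist of a root only. For $d\ge1$, form $H_d$ from $H$ by identifying each of the $p$ non-root points with the root of a separate copy of $H_{d-1}$. The root of $H_d$ is that of $H$. Then $H_d$ has at least $p^d$ points. By Claim~\ref{cla:glue}, it is weakly $t$-partition-connected whenever $H$ is.

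\begin{CLA}\label{cla:short}
Let $q\ge1$, and suppose that every closed trail of $I(H)$ through the root contains at most $q$ other points. Then, for fixed $H$ and $k\ge1$, we have $\cir(K_k\vee L(H_d))=O(d^2q^d)$.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:short}]
Let $h=|V(I(H))|$, and let $f(d)$ be the largest number of vertices on a closed trail of $I(H_d)$ through the root. Removing from such a trail its excursions into the copies of $I(H_{d-1})$ leaves a closed trail of $I(H)$ through the root. Hence the trail meets at most $q$ of these copies. Its excursions into any one copy together form a closed trail through the root of that copy. Thus $f(d)\le h+qf(d-1)$. As $f(0)=1$, we get $f(d)\le h(d+1)q^d$.

Let $d\ge 1$, and let $T$ be any trail of $I(H_d)$. Each point $v$ is the root of a copy of some $H_j$ in the construction. Let $B_v$ be the incidence graph of that copy, and call $v$ \emph{special} if $B_v$ contains an end of $T$. The root of $H_d$ is special, and there are at most $2(d+1)$ special points. If $v$ is not special, then $T$ can enter and leave $B_v$ only through $v$. In this case the part of $T$ in $B_v$ is empty or forms a closed trail through $v$, so it has at most $h(d+1)q^d$ vertices.

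Every vertex of $I(H_d)$ lies in a copy of $I(H)$ rooted at a special point, or in $B_v$ for a non-special point $v$ of such a copy. Therefore
\[
|V(T)|\le 2(d+1)\big(h+ph(d+1)q^d\big)=O(d^2q^d).
\]
The cliques $Q_a$ of $L(H_d)$ have size at most $2\Delta(I(H))+1$. By Claim~\ref{cla:trail}, every path of $L(H_d)$ therefore has $O(d^2q^d)$ vertices. Finally, the vertices of a cycle of $K_k\vee L(H_d)$ are covered by the $k$ added vertices and at most $k$ paths of $L(H_d)$.
\end{proof}

\medskip
\noindent\emph{Proof of Theorem~\ref{main}.}
Let $H$ be given by Theorem~\ref{thm:hypergraph}, and choose a root $r$. By Claim~\ref{cla:trail}, $L(H)$ is not Hamiltonian.

For (1), let $k\ge3$. Let $H'$ consist of $2k+3$ copies of $H$ that share $r$ and are otherwise disjoint, and put $G=K_k\vee L(H')$. By Claims~\ref{cla:tough} and~\ref{cla:glue}, $G$ is $t$-tough. It has minimum degree at least $k$ and order at most $4k|V(L(H))|$.

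Suppose that $G$ has a Hamilton path. Deleting the $k$ added vertices leaves at most $k+1$ disjoint paths that cover $L(H')$. They have at most $2k+2$ ends. Hence, for one of the copies of $H$, the set $U=V(L(H))\setminus\{r\}$ contains none of these ends. Only the vertices of $U\cap Q_r$ have neighbors in $L(H')-U$. So the restrictions of our paths to $U$ are disjoint paths that cover $U$ and have all their ends in the clique $Q_r$. Joining them one after another and closing up through $r$ gives a Hamilton cycle of $L(H)$, a contradiction.

For (2), let $G=K_3\vee L(H_d)$, and let $p\ge2$ be the number of non-root points of $H$. The graph $G$ is $t$-tough and has $n\ge p^d$ vertices. Claim~\ref{cla:short} applies with $q=p-1$. If $\varepsilon>0$ is small enough that $p^{1-\varepsilon}>p-1$, then $\cir(G)\le n^{1-\varepsilon}$ for all large $d$.
\qqed

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:threshold}.}
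Part (1) follows from Theorems~\ref{thm:subgraph} and~\ref{thm:jw}. Here the constant $a$ and the small values of $n$ are absorbed by decreasing the exponent, as each graph in question contains a cycle.

For (2), let $H$ have three points and two hyperedges, each containing all three points. Then $w_H(\cP)=2(|\cP|-1)$ for every partition $\cP$. So $G=K_2\vee L(H_d)$ is $2$-tough, and it has $n\ge 2^d$ vertices. A closed trail of $I(H)$ uses at most two edges at each hyperedge, and hence contains at most two points. Claim~\ref{cla:short} with $q=1$ gives $\cir(G)=O(d^2)=O(\log^2n)$.
\qqed

By Theorem~\ref{thm:jw}, the last examples also show that no bound on the maximum degree is possible in Theorem~\ref{thm:subgraph} when $t=2$.

\section{Proof of Theorem~\ref{thm:hypergraph}}\label{sec:hyper}

Let $Z$ be the hypergraph with the nine points $r,s,z,x_1,x_2,y_1,y_2,u_1,u_2$ and the nine hyperedges
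\begin{gather*}
\{r,x_1,u_1\},\qquad \{r,x_2,u_2\},\qquad \{s,y_1,u_2\},\qquad \{s,y_2,u_1\},\\
\{z,u_1,u_2\},\qquad \{z,x_1,y_1\}\ \text{(twice)},\qquad \{z,x_2,y_2\}\ \text{(twice)}.
\end{gather*}
Exchanging the indices $1$ and $2$ is a symmetry of $Z$. Let $Z^+$ be $Z$ with the additional hyperedge $\{r,s\}$.

Choose an odd integer $m\ge3$ with $\frac{19}{8}-\frac1m\ge t$. Take copies $Z_1,\dots,Z_m$ of $Z$ that share the point $r$ and are otherwise disjoint, and let $s_i$ be the copy of $s$ in $Z_i$. Let $H$ be the union of these copies together with one more hyperedge
\[
g=\{s_1,\dots,s_m\}.
\]
We show that $H$ has both required properties.

Three ingredients of this construction are classical. The doubled triple is the hypergraph form of the eight-vertex building block of~\cite{BBV}. The four triples through $r$ and $s$ are arranged like the neighbors of an edge in the Petersen graph. Bringing an odd number of forced edges together at one vertex is the device of Tutte~\cite{Tutte}. The new feature is the point $z$. The two doubled triples use up both edges of a spanning trail at $z$. Thus the presence of $z$ in $\{z,u_1,u_2\}$ raises the partition-connectivity but is of no use to the trail.

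\begin{CLA}\label{cla:Z}
No closed trail of $I(Z)$ contains all nine points.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:Z}]
Suppose that $T$ is such a trail. It has at least two edges at each of the nine points. It has at most two edges at each of the nine hyperedges, since these have degree three in $I(Z)$. Hence equality holds everywhere, and $T$ is a Hamilton cycle of $I(Z)$. This gives a cycle $C$ on the nine points in which each hyperedge supplies exactly one edge, joining two of its points.

For $i\in[1,2]$, the two copies of $\{z,x_i,y_i\}$ supply different edges, so at least one of them supplies an edge at $z$. Since $z$ has degree two in $C$, they supply $x_iy_i$ and exactly one edge at $z$. For the same reason, $\{z,u_1,u_2\}$ supplies $u_1u_2$. Thus $C$ contains the edge $u_1u_2$ and a path $P$ with vertex set $\{x_1,y_1,z,x_2,y_2\}$. One end of $P$ is in $\{x_1,y_1\}$ and the other is in $\{x_2,y_2\}$.

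Each of $r$ and $s$ lies in just two hyperedges, and both must supply an edge at that point. So on $C$, the point $r$ has one neighbor in $\{x_1,u_1\}$ and one in $\{x_2,u_2\}$, while $s$ has one neighbor in $\{y_1,u_2\}$ and one in $\{y_2,u_1\}$. This accounts for all edges of $C$. The components of $C-\{r,s\}$ are therefore $P$ and $u_1u_2$, and $r$ is adjacent to an end of each.

By symmetry, we may assume that the neighbors of $r$ are $x_1$ and $u_2$. Then $y_1$ is an internal vertex of $P$, and the neighbors of $u_2$ are $r$ and $u_1$. Hence $s$ has no neighbor in $\{y_1,u_2\}$, a contradiction.
\end{proof}

\begin{CLA}\label{cla:H}
No closed trail of $I(H)$ contains all the points of $H$.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:H}]
Suppose that $T$ is such a trail. It has an even number of edges at $g$. As $m$ is odd, it avoids the edge $s_ig$ for some $i\in[1,m]$. So $T$ can enter and leave $I(Z_i)$ only through $r$. Removing its excursions outside $I(Z_i)$ leaves a closed trail of $I(Z_i)$ through all nine points, contrary to Claim~\ref{cla:Z}.
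\end{proof}

\begin{CLA}\label{cla:Zplus}
The hypergraph $Z^+$ is weakly $\frac{19}{8}$-partition-connected.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:Zplus}]
For a nonempty set $X$ of points, let $\iota(X)$ be the sum of $|e\cap X|-1$ over the hyperedges $e$ of $Z^+$ that meet $X$. The sum of $|e|-1$ over all hyperedges is $19$, so $w_{Z^+}(\cP)=19-\sum_{X\in\cP}\iota(X)$. It is enough to prove that
\begin{equation}\label{eq:sparse}
\iota(X)\le\tfrac{19}{8}(|X|-1),
\end{equation}
since then $w_{Z^+}(\cP)\ge 19-\frac{19}{8}(9-|\cP|)=\frac{19}{8}(|\cP|-1)$.

Let $Y=X\setminus\{z\}$. Five hyperedges of $Z^+$ avoid $z$, and we let $\mu$ be the number of them that meet $Y$. We let each of these five hyperedges distribute one unit of weight among its points. The hyperedge $\{r,s\}$ gives $\frac12$ to each of its points. Each of the four triples gives $\frac1{16}$ to its point in $\{r,s\}$, gives $\frac5{16}$ to its point in $\{u_1,u_2\}$, and gives $\frac58$ to its third point. Every point other than $z$ receives exactly $\frac58$. Hence $\mu\ge\frac58|Y|$.

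The point $z$ lies in five hyperedges of $Z^+$, and every other point lies in three. If $z\in X$, then
\[
\iota(X)=(3|Y|+5)-(\mu+5)\le\tfrac{19}{8}|Y|,
\]
which is~\eqref{eq:sparse}. Suppose that $z\notin X$, and let $\nu$ be the number of hyperedges through $z$ that meet $X$. Then
\[
\iota(X)=3|X|-\mu-\nu\le\tfrac{19}{8}|X|-\nu,
\]
which gives~\eqref{eq:sparse} when $\nu\ge3$.

If $\nu\le2$, then $X$ is contained in $\{r,s,u_1,u_2\}$, or in $\{r,s,x_i,y_i\}$ for some $i\in[1,2]$. No hyperedge has three points in one of these sets. The intersections of size two form $K_4$ in the first case, and a $4$-cycle with one edge doubled in the second. Each of these is a union of two forests, so $\iota(X)\le2(|X|-1)$.
\end{proof}

\begin{CLA}\label{cla:Hstrong}
The hypergraph $H$ is weakly $(\frac{19}{8}-\frac1m)$-partition-connected.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:Hstrong}]
Let $\cP$ be a partition of the points of $H$, let $R$ be the class of $r$, and let $\cP_i$ be the partition induced on $Z_i$. Let $a=|g\setminus R|$, and let $b\le a$ be the number of classes other than $R$ that meet $g$. Every class other than $R$ meets some $Z_i$, and a class containing $j$ points of $g$ meets at least $j$ of the copies. Hence
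\[
\sum_{i=1}^m(|\cP_i|-1)\ge |\cP|-1+a-b.
\]
By Claim~\ref{cla:Zplus},
\[
\sum_{i=1}^m w_{Z_i}(\cP_i)\ge \tfrac{19}{8}\sum_{i=1}^m(|\cP_i|-1)-a.
\]
The hyperedge $g$ contributes $b-\eta$ to $w_H(\cP)$, where $\eta=1$ if $a=m$ and $\eta=0$ otherwise. Altogether,
\[
w_H(\cP)\ge\tfrac{19}{8}(|\cP|-1)+\tfrac{11}{8}(a-b)-\eta.
\]
The right side is at least $\frac{19}{8}(|\cP|-1)$ unless $a=b=m$. In that case $|\cP|-1\ge m$, so $\eta\le\frac1m(|\cP|-1)$.
\end{proof}

Claims~\ref{cla:H} and~\ref{cla:Hstrong} prove Theorem~\ref{thm:hypergraph}.
\qqed

\section{Proof of Theorem~\ref{thm:subgraph}}\label{sec:sub}

We raise the connectivity in three steps. In each step, toughness gives a fractional solution with bounded degrees, which we then round. The rounding uses the method of Jain~\cite{Jain}, as developed for degree bounds by Bansal, Khandekar, and Nagarajan~\cite{BKN} and for vertex connectivity in~\cite{EV,FNR}. We prove everything that we need from it.

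Let $G$ be $t$-tough with at least four vertices. Since $t>2$, the graph $G$ is $3$-connected. Write $V=V(G)$, put $b=37\gamma$, and fix a set $R$ of three vertices. Let $A$ be the set of ordered pairs $(u,v)$ with $uv\in E(G)$. We call $(u,v)$ an \emph{arc} with \emph{tail} $u$ and \emph{head} $v$. For $S\subseteq V$, let $A_S$ be the set of arcs with tail in $S$, and write $A_u$ for $A_{\{u\}}$.

For $F\subseteq A$ and $X\subseteq V$, let $N_F(X)$ be the set of vertices outside $X$ that are tails of arcs of $F$ with head in $X$. We say that $F$ is \emph{$j$-good} if $|N_F(X)|\ge j$ for every nonempty $X\subseteq V\setminus R$. The empty set is $0$-good. The set $A$ is $3$-good, because $N_A(X)$ either contains $R$ or is a cutset of $G$.

Fix $j\in[0,2]$ and a $j$-good set $F$, and write $X^*=X\cup N_F(X)$. A nonempty set $X\subseteq V\setminus R$ is \emph{tight} if $|N_F(X)|=j$. An arc \emph{covers} $X$ if its head is in $X$ and its tail is outside $X^*$. Let $\chi_X\in\{0,1\}^A$ be the indicator vector of the arcs that cover $X$. A \emph{cover} is a set $J\subseteq A$ such that each tight set is covered by an arc of $J$. Thus $A$ is a cover, and $F\cup J$ is $(j+1)$-good for every cover $J$. Our aim is to find a cover with bounded degrees.

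\begin{CLA}\label{cla:uncross}
If $X$ and $Y$ are intersecting tight sets, then $X\cap Y$ and $X\cup Y$ are tight, and
$\chi_{X\cap Y}+\chi_{X\cup Y}\le\chi_X+\chi_Y$.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:uncross}]
We have $(X\cup Y)^*=X^*\cup Y^*$ and $(X\cap Y)^*\subseteq X^*\cap Y^*$. Hence
\[
2j\le|N_F(X\cap Y)|+|N_F(X\cup Y)|\le|N_F(X)|+|N_F(Y)|=2j.
\]
So both sets are tight, and $(X\cap Y)^*=X^*\cap Y^*$. It follows that an arc covering one of $X\cap Y$ and $X\cup Y$ covers one of $X$ and $Y$. An arc covering both of the former sets covers both of the latter.
\end{proof}

Two sets \emph{overlap} if they intersect and neither contains the other. A family is \emph{laminar} if no two of its members overlap. The \emph{children} of a member $Y$ of such a family are the maximal members properly contained in $Y$.

\begin{CLA}\label{cla:count}
Let $\cL$ be a laminar family of tight sets with $\ell$ minimal members, and let $W\subseteq V$. Suppose that $W$ meets $Y^*\setminus X^*$ whenever $X$ is the only child of $Y$. Then $|\cL|\le|W|+6\ell$.
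\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:count}]
At most $2\ell$ members have a number of children different from one. So $\cL$ splits into at most $2\ell$ chains $X_0\subset\dots\subset X_p$ in which $X_{i-1}$ is the only child of $X_i$ for each $i\in[1,p]$. For such a chain, the $p$ sets $X_i^*\setminus X_{i-1}^*$ are disjoint subsets of $(X_p\setminus X_0)\cup N_F(X_p)$, and each of them meets $W$. Therefore
\[
p+1\le|W\cap(X_p\setminus X_0)|+3.
\]
The smallest member of $\cL$ containing a given vertex of $X_p\setminus X_0$ belongs to this chain. Thus the sets $X_p\setminus X_0$ of different chains are disjoint, and summing over the chains proves the claim.
\end{proof}

The next claim is where we need $t>2$.

\begin{CLA}\label{cla:few}
Let $S\subseteq V$ be nonempty, and let $J\subseteq A_S$ be minimal such that $J\cup A_{V\setminus S}$ is a cover. Then $|J|\le b|S|$.
\end{CLA}

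\begin{proof}[Proof of Claim~\ref{cla:few}]
Put $J'=J\cup A_{V\setminus S}$. For each $e\in J$, some tight set is covered by $e$ and by no other arc of $J'$. Let $X_e$ be a minimal such set. These sets are distinct.

Suppose that $e\ne f$ and $X_e\cap X_f\ne\emptyset$. Each of $X_e\cap X_f$ and $X_e\cup X_f$ is tight and so is covered by an arc of $J'$. By the inequality in Claim~\ref{cla:uncross}, exactly one arc of $J'$ covers $X_e\cap X_f$, and it is $e$ or $f$. By minimality, $X_e\cap X_f$ equals $X_e$ or $X_f$. So $\cL=\{X_e:e\in J\}$ is laminar. If $X_f\subsetneq X_e$, then $f$ covers $X_f$ but not $X_e$, and so its tail lies in $S\cap(X_e^*\setminus X_f^*)$. By Claim~\ref{cla:count}, we have $|J|\le|S|+6\ell$, where $\ell$ is the number of minimal members of $\cL$.

The minimal members are pairwise disjoint, so at least $\ell-|S|$ of them avoid $S$. Form a graph on those that avoid $S$ by joining $X$ and $Y$ when $N_F(X)$ meets $Y$ or $N_F(Y)$ meets $X$. As $|N_F(X)|\le2$, every subgraph of this graph has average degree at most four. It is therefore $5$-colorable, and it has an independent set $\{Y_1,\dots,Y_p\}$ with $5p\ge\ell-|S|$. Let
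\[
T=S\cup N_F(Y_1)\cup\dots\cup N_F(Y_p).
\]
The set $T$ is disjoint from each $Y_i$. It contains all neighbors of $Y_i$ in $G$ outside $Y_i$, because no arc of $A_{V\setminus S}$ covers $Y_i$. Hence $c(G-T)\ge p$. So either $p\le1$ or $tp\le|T|\le|S|+2p$. In both cases $p\le\gamma|S|$. Thus $\ell\le6\gamma|S|$, and $|J|\le37\gamma|S|$.
\end{proof}

A \emph{fractional cover} is a nonnegative vector $x\in\mathbb{R}^A$ with $x\cdot\chi_X\ge1$ for every tight set $X$. For a set $B$ of arcs, we write $x(B)$ for the sum of the entries of $x$ on $B$.

\begin{CLA}\label{cla:frac}
There is a fractional cover $x$ with $x(A_u)\le b$ for every $u\in V$.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:frac}]
Give the vertices arbitrary nonnegative weights, and list them as $v_1,\dots,v_n$ so that their weights satisfy $\lambda_1\ge\dots\ge\lambda_n$. Start from the cover $A$ and examine the arcs of $A_{v_1}$, then those of $A_{v_2}$, and so on. Delete the examined arc whenever the remaining arcs still form a cover. Let $J$ be the final cover.

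For each $p\in[1,n]$ and $S=\{v_1,\dots,v_p\}$, the set $J\cap A_S$ satisfies the hypothesis of Claim~\ref{cla:few}. Hence $\sum_{i=1}^p|J\cap A_{v_i}|\le bp$, and summation by parts gives
\[
\sum_{i=1}^n\lambda_i|J\cap A_{v_i}|\le b\sum_{i=1}^n\lambda_i.
\]
Such a cover exists for every choice of weights. By the minimax theorem, some convex combination $x$ of indicator vectors of covers satisfies $x(A_u)\le b$ for all $u\in V$.
\end{proof}

\begin{CLA}\label{cla:round}
There is a cover in which every vertex is the tail of at most $6b+2$ arcs.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:round}]
For a fractional cover $x$, let $W(x)$ be the set of vertices that are tails of more than $6b+2$ arcs in the support of $x$. By Claim~\ref{cla:frac}, there are fractional covers with $x(A_u)\le b$ for all $u\in W(x)$. Choose one for which $W=W(x)$ is as small as possible. If $W=\emptyset$, then the support of $x$ is the required cover. Suppose that $W\ne\emptyset$.

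Split the support of $x$ into the set $B$ of arcs with tail in $W$ and the set $J$ of the other arcs. Let $\cT$ be the family of tight sets covered by no arc of $J$. Consider the polytope of nonnegative vectors $y$ supported in $B$ that satisfy
\[
y\cdot\chi_X\ge1\quad(X\in\cT)
\qquad\text{and}\qquad
y(A_u)\le b\quad(u\in W).
\]
It contains the restriction of $x$ to $B$. Let $y$ be an extreme point, let $B'$ be its support, and let $\cE=\{X\in\cT:y\cdot\chi_X=1\}$. Write $\chi'_X$ for the restriction of $\chi_X$ to $B'$. By Claim~\ref{cla:uncross}, if $X,Y\in\cE$ intersect, then $X\cap Y,X\cup Y\in\cE$ and
\begin{equation}\label{eq:modular}
\chi'_{X\cap Y}+\chi'_{X\cup Y}=\chi'_X+\chi'_Y.
\end{equation}

Let $\cL_0$ be a maximal laminar subfamily of $\cE$. We check that the vectors $\chi'_Y$ with $Y\in\cL_0$ span all the vectors $\chi'_X$ with $X\in\cE$. If not, take a counterexample $X$ that overlaps the fewest members of $\cL_0$. By the maximality of $\cL_0$, it overlaps some $Y\in\cL_0$. As $\cL_0$ is laminar, each member that overlaps $X\cap Y$ or $X\cup Y$ also overlaps $X$, whereas $Y$ overlaps neither of these two sets. So $\chi'_{X\cap Y}$ and $\chi'_{X\cup Y}$ are in the span. By~\eqref{eq:modular}, so is $\chi'_X$, a contradiction.

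Choose $\cL\subseteq\cL_0$ whose vectors form a basis of this span. Since $y$ is an extreme point, we have $|B'|\le|\cL|+|W|$. No arc covers two minimal members of $\cL$, so the number of minimal members is at most $y(B)\le b|W|$. Now let $X$ be the only child of $Y$ in $\cL$. We have $\chi'_X\ne\chi'_Y$ and $y\cdot\chi_X=y\cdot\chi_Y$, so some arc of $B'$ covers $X$ but not $Y$. Its tail lies in $W\cap(Y^*\setminus X^*)$. Thus Claim~\ref{cla:count} applies, and
\[
|B'|\le|\cL|+|W|\le(6b+2)|W|.
\]

Hence some vertex of $W$ is the tail of at most $6b+2$ arcs of $B'$. Let $x'$ be equal to $1$ on $J$ and to $y$ elsewhere. Then $x'$ is a fractional cover, $W(x')\subsetneq W$, and $x'(A_u)\le b$ for all $u\in W$. This contradicts the choice of $x$.
\end{proof}

\begin{CLA}\label{cla:heads}
In a minimal cover, no two arcs have the same head.
\end{CLA}

\begin{proof}[Proof of Claim~\ref{cla:heads}]
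Suppose that distinct arcs $e$ and $f$ of a minimal cover $J$ have the same head. There are tight sets $X$ and $Y$ such that $e$ is the only arc of $J$ covering $X$, and $f$ is the only arc of $J$ covering $Y$. Both sets contain the common head. By Claim~\ref{cla:uncross}, $X\cup Y$ is tight and is covered by $e$ or $f$. That arc then covers both $X$ and $Y$, a contradiction.
\end{proof}

By Claims~\ref{cla:round} and~\ref{cla:heads}, a $j$-good set can be made $(j+1)$-good by adding at most $6b+3$ arcs at each vertex. Doing this for $j=0,1,2$ gives a $3$-good set $F$. Let $G'$ be the spanning subgraph of $G$ formed by the edges underlying $F$ together with, for each pair of vertices of $R$, three internally disjoint paths of $G$ joining that pair. Then
\[
\Delta(G')\le3(6b+3)+9\le700\gamma.
\]

Let $T\subseteq V$ with $|T|\le2$. Since $F$ is $3$-good, every component of $G'-T$ meets $R$. Any two vertices of $R\setminus T$ are joined in $G'-T$ by one of the added paths. Hence $G'-T$ is connected. So $G'$ is $3$-connected, and Theorem~\ref{thm:subgraph} follows.
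\qqed

\end{document}
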